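\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\ts}{\mathbf{t}}
\newcommand{\Pv}{\mathsf{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Hom}{\operatorname{Hom}}
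\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Perv}{\operatorname{Perv}}
\newcommand{\Coh}{\operatorname{Coh}}

\title{Intervals of $t$-structures and Beilinson's equivalence\\ for every perversity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beilinson proved that the constructible derived category of an algebraic variety is the bounded derived category of its perverse sheaves for the middle perversity, and he asked whether this holds for other perversities. Nori and Barrett settled the case of the zero perversity. We prove that the answer is affirmative for every perversity, for complex and for $\ell$-adic sheaves, with field or integral coefficients. The proof develops the study of hearts of intervals and of cogenerating hearts by Argud\'in-Monroy, Mendoza and Parra. Its main step concerns a square of $t$-structures in which two opposite sides are intervals with the same heart: if the hearts of the two middle vertices have the ambient category as their derived category, then so do those of the top and bottom vertices. The same argument applies to equivariant perverse coherent sheaves.
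\end{abstract}

\section{Introduction}

The heart $\Hc$ of a bounded $t$-structure on a triangulated category $\D$ comes, in practice, with a realization functor $D^b(\Hc)\to\D$ \cite{BBD}. We call the $t$-structure \emph{faithful} when this functor is an equivalence. The $t$-structures for which this theory was created live on the constructible derived category $D^b_c(X)$ of an algebraic variety $X$. There is one for each \emph{perversity}, that is, for each integer-valued function $p$ of the dimension such that
\[
0\le p(e)-p(e+1)\le 2 .
\]
Its heart is the category ${}^p\!\Perv(X)$ of $p$-perverse sheaves. Up to shift, there are $3^n$ perversities for a variety of dimension $n$.

In 1987 Beilinson showed that the middle perversity $p(e)=-e$ is faithful, and he asked whether the same is true for other perversities, for instance for ordinary constructible sheaves \cite[Thm.~1.3 and the remarks after it]{Be}. That instance, $p=0$, was settled by Nori for complex varieties \cite{No} and by Barrett over algebraically closed fields of any characteristic \cite{Ba}. Verdier duality then gives the case $p(e)=-2e$ for field coefficients. For sheaves constructible along a fixed triangulation, arbitrary perversities were treated by Polishchuk \cite{Pl}. For algebraic varieties we know of no earlier result beyond the three perversities above. The proofs in those cases use that extension by zero from an affine open subset is $t$-exact, or the dual fact, and both fail in general (see Example \ref{ex:threefold}).

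Our tools come from recent work on intervals of $t$-structures. Adachi, Enomoto and Tsukamoto attached a heart $\Hc_{[\ts_1,\ts_2]}$ to every interval $[\ts_1,\ts_2]$ \cite{AET}. Argud\'in-Monroy, Mendoza and Parra studied how these hearts decompose and when they have tilting objects \cite{AMP}. For the extended heart $\C=\Hc\star\Sigma^{-1}\Hc$ of a $t$-structure, the decisive condition in their work is that $\Hc$ be cogenerating in $\C$. They show that this means that the product can be reversed, $\C=\Sigma^{-1}\Hc\star\Hc$, and they verify it for certain tilts by moving factors past one another \cite[Cors.~5.23 and 5.25]{AMP}. We take over this point of view. Faithfulness is the reversal of such a product in all degrees, and we shall see that hearts of intervals govern how reversibility passes from one $t$-structure to another.

The purpose of this paper is to answer Beilinson's question. We prove that
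\[
D^b({}^p\!\Perv(X,\Lambda))\longrightarrow D^b_c(X,\Lambda)
\]
is an equivalence for every variety $X$ and every perversity $p$ (see Theorem \ref{thm:main}). This holds for complex varieties, with coefficients in any field or in $\ZZ$. It also holds for $\ell$-adic sheaves over an algebraically closed or finite field, with finite, integral or rational coefficients. Over any other perfect field it holds as soon as it holds in dimension zero, where there is only one perversity up to shift. Beilinson's paper also deals with holonomic $D$-modules, which are not considered here.

The content is arranged as follows. Section 2 recalls intervals of $t$-structures, realization functors and perverse sheaves.

Section 3 takes place in an arbitrary triangulated category. We first express faithfulness in terms of cogenerating hearts (see Proposition \ref{prop:cogen}). We then consider $t$-structures $\ts_0\le\ts_1,\ts_2\le\ts_3$ with $\Hc_{[\ts_0,\ts_1]}=\Hc_{[\ts_2,\ts_3]}$, and show that $\ts_0$ and $\ts_3$ are faithful whenever $\ts_1$ and $\ts_2$ are (see Theorem \ref{thm:square}). It follows that a family of perverse $t$-structures is faithful once its two extreme members are (see Theorem \ref{thm:family}).

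Section 4 deals with the extreme perversities $p(e)=0$ and $p(e)=-2e$. We give a short proof of the theorem of Nori and Barrett, in the stronger form needed for integral coefficients and for other base fields (see Theorem \ref{thm:flat}).

In Section 5 we deduce the main theorem. Beilinson's theorem is not used, and so it receives a proof without nearby cycles. We also obtain the corresponding equivalence for equivariant perverse coherent sheaves (see Theorem \ref{thm:coherent}), and we close with examples.

\section{Preliminaries}

Let $\D$ be a triangulated category with shift $\Sigma$. For classes $\mathcal X,\mathcal Y\subseteq\D$, we write $\mathcal X\star\mathcal Y$ for the class of objects $K$ that occur in a triangle $X\to K\to Y\to\Sigma X$ with $X\in\mathcal X$ and $Y\in\mathcal Y$. This product is associative \cite[1.3.10]{BBD}.

\subsection{Intervals of $t$-structures}

As in \cite{AET,AMP}, we record a $t$-structure by its \textbf{$s$-torsion pair} $\ts=(\U,\V)=(\D^{\le0},\D^{\ge1})$. Thus $\Hom(\U,\V)=0$, $\Sigma\U\subseteq\U$ and $\D=\U\star\V$. The heart is $\Hc=\D^{\le0}\cap\D^{\ge0}$. The truncation functors are $\tau^{\le m},\tau^{\ge m}$ and the cohomology functors are $H^m$. We say that $\ts$ is \textbf{bounded} if every object lies in $\D^{\ge -m}\cap\D^{\le m}$ for some $m$.

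\begin{defn}\cite{AET}
Let $\ts_1=(\U_1,\V_1)$ and $\ts_2=(\U_2,\V_2)$ be $t$-structures on $\D$. We write $\ts_1\le\ts_2$ if $\U_1\subseteq\U_2$, or equivalently $\V_2\subseteq\V_1$. In that case the \textbf{heart of the interval} $[\ts_1,\ts_2]$ is
\[
\Hc_{[\ts_1,\ts_2]}:=\V_1\cap\U_2 .
\]
\end{defn}

The next lemma is part of \cite[Lem.~3.11]{AET}; see also \cite[Lem.~3.1]{AMP}.

\begin{lem}\label{lem:interval}
Let $\ts_1\le\ts_2$ and $K\in\U_2$. Then the truncation $\tau_1^{\ge1}K$ with respect to $\ts_1$ belongs to $\Hc_{[\ts_1,\ts_2]}$.
\end{lem}

\begin{proof}
It belongs to $\V_1$ by definition, and to $\U_2\star\Sigma\U_1\subseteq\U_2$ by the rotated truncation triangle.
\end{proof}

\begin{rem}\label{rem:op}
If $(\U,\V)$ is a $t$-structure on $\D$, then $(\V,\U)$ is a $t$-structure on $\D^{\mathrm{op}}$. This correspondence reverses the order and preserves boundedness, hearts of intervals, and the condition $\D=\V\star\U$.
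\end{rem}

\subsection{Realization functors}

\begin{defn}\label{def:faithful}
A bounded $t$-structure with heart $\Hc$ is \textbf{faithful} if every morphism $A\to\Sigma^mB$, with $A,B\in\Hc$ and $m\ge2$, is a composite
\[
A\to\Sigma A_1\to\Sigma^2A_2\to\cdots\to\Sigma^{m-1}A_{m-1}\to\Sigma^mB
\]
with all $A_i\in\Hc$.
\end{defn}

This property is invariant under shifting the $t$-structure. A \textbf{realization functor} is a triangle functor $D^b(\Hc)\to\D$ extending the inclusion of $\Hc$. One exists whenever $\D$ is a full triangulated subcategory of the derived category of an abelian category, as is the case in all our applications; see \cite[\S3.1]{BBD} and \cite[Appendix]{Be}.

\begin{thm}[{\cite[Prop.~3.1.16]{BBD}, \cite[\S2]{CHZ}}]\label{thm:real}
A realization functor of a bounded $t$-structure is an equivalence if and only if the $t$-structure is faithful.
\end{thm}

\subsection{Constructible and perverse sheaves}

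A \textbf{variety} is a separated scheme of finite type over a field $k$.

\begin{setting}\label{setting}
We work in one of the following two situations.
\begin{enumerate}
\item $k=\mathbb C$, and $\Lambda$ is a field or a principal ideal domain with finite residue fields. Sheaves are algebraically constructible sheaves of $\Lambda$-modules for the complex topology.
\item $k$ is a perfect field and $\ell$ is a prime invertible in $k$. The ring $\Lambda$ is a finite field of characteristic $\ell$, a finite extension of $\QQ_\ell$, the ring of integers of such an extension, or $\overline{\QQ}_\ell$. Sheaves are constructible \'etale or $\ell$-adic sheaves of $\Lambda$-modules.
\end{enumerate}
\end{setting}

We write $D^b_c(X)=D^b_c(X,\Lambda)$. Its standard $t$-structure is $(D^{\le0},D^{\ge1})$, with cohomology sheaves $\mathsf H^iK$. \textbf{Lisse} sheaves are local systems with finitely generated stalks, and in situation (b) stalks are taken at geometric points. We use the six operations, proper base change and Verdier duality $\DD$, together with two further standard facts. References are \cite{Ac} for (a) and \cite{SGA4,BBD,BS} for (b).

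\begin{enumerate}[label=(F\arabic*)]
\item \emph{Artin vanishing} \cite[XIV]{SGA4}. If $f\colon Y\to B$ is affine and $G$ is a sheaf on $Y$, then the support of $R^qf_*G$ has dimension at most $\dim Y-q$.
\item \emph{Relative purity} \cite[XVI]{SGA4}. Let $Y\to B$ be smooth, let $E\subseteq Y$ be a divisor that is smooth over $B$, and let $u\colon Y\setminus E\to Y$ be the inclusion. If $G$ is a sheaf on $Y$ that is lisse near $E$, then the formation of $Ru_*u^*G$ commutes with restriction to the fibres over $B$.
\end{enumerate}

\begin{defn}
For integers $n\ge0$ and $c\ge1$, let $\Pv(n,c)$ be the set of functions $p\colon\{0,\dots,n\}\to\ZZ$ with $0\le p(e)-p(e+1)\le c$ for all $e<n$. Its \textbf{extreme} elements are the functions $e\mapsto0$ and $e\mapsto-ce$.
\end{defn}

The set $\Pv(n,c)$ is closed under pointwise minima and maxima and under the addition of constants.

Let $\dim X\le n$. A \textbf{perversity} is an element $p\in\Pv(n,2)$. Given $K\in D^b_c(X)$, choose a stratification of $X$ by smooth connected subvarieties $i_S\colon S\to X$ such that $i_S^*K$ and $i_S^!K$ have lisse cohomology sheaves. One defines
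\begin{align*}
K\in{}^pD^{\le m}&\iff i_S^*K\in D^{\le p(\dim S)+m}\ \text{ for all }S,\\
K\in{}^pD^{\ge m}&\iff i_S^!K\in D^{\ge p(\dim S)+m}\ \text{ for all }S.
\end{align*}
These conditions do not depend on the stratification, and $\ts_p:=({}^pD^{\le0},{}^pD^{\ge1})$ is a bounded $t$-structure \cite[\S\S2.1--2.2]{BBD}. (In that reference $p$ is written as a function of $2\dim S$.) Its heart is ${}^p\!\Perv(X,\Lambda)$. The zero perversity gives the standard $t$-structure.

\section{Cogenerating hearts and squares of $t$-structures}

Let $\ts=(\U,\V)$ be a bounded $t$-structure on $\D$ with heart $\Hc$, and put
\[
\C_m:=\D^{\ge0}\cap\D^{\le m}=\Hc\star\Sigma^{-1}\Hc\star\cdots\star\Sigma^{-m}\Hc .
\]
The class $\C_1$ is the extended heart of \cite{AMP}. Following that paper, $\Hc$ is \textbf{cogenerating} in $\C_m$ if each $K\in\C_m$ fits in a triangle $K\to N\to K'\to\Sigma K$ with $N\in\Hc$ and $K'\in\C_m$. By the long exact cohomology sequence, this says that there is a morphism $f\colon K\to N$ with $N\in\Hc$ and $H^0(f)$ a monomorphism. Equivalently, $K\in\V\star\Hc$.

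For $m=1$ the passage between cogenerating hearts and reversed products is \cite[Cor.~5.23(c)]{AMP}. In other language, the following equivalences are also contained in Positselski's discussion of silly filtrations \cite[App.~B]{Po}. We include the proof.

\begin{prop}\label{prop:cogen}
For a bounded $t$-structure $\ts=(\U,\V)$, the following conditions are equivalent.
\begin{enumerate}
\item $\ts$ is faithful.
\item $\Hc$ is cogenerating in $\C_m$ for every $m\ge0$; that is, $\D^{\ge0}=\V\star\Hc$.
\item $\D=\V\star\U$.
\item $\U=\Hc\star\D^{\le-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) $\Rightarrow$ (b). We prove $\C_m\subseteq\V\star\Hc$ by induction on $m$, the case $m=0$ being clear. For $m\ge1$ we have
\[
\C_m=\C_{m-1}\star\Sigma^{-m}\Hc\subseteq\V\star(\Hc\star\Sigma^{-m}\Hc).
\]
As $\V$ is closed under extensions, it suffices to treat an object $K$ in a triangle
\[
\Sigma^{-m-1}A\xrightarrow{\ \xi\ }B\to K\to\Sigma^{-m}A\qquad(A,B\in\Hc).
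\]
By (a), $\xi$ factors through a morphism $\Sigma^{-1}Q\to B$ with $Q\in\Hc$. The latter defines an exact sequence $0\to B\to N\to Q\to0$ in $\Hc$, and $B\to N$ annihilates $\xi$. Hence $B\to N$ extends to a morphism $K\to N$, which is a monomorphism on $H^0K=B$.

(b) $\Rightarrow$ (a). Let $\xi\colon A\to\Sigma^mB$ with $m\ge2$, and let $K$ be the cone of $\Sigma^{-m}\xi$. Then $K\in\C_{m-1}$ and $H^0K=B$. By (b) there is a monomorphism $B\to N$ in $\Hc$ that factors through $K$ and so annihilates $\Sigma^{-m}\xi$. If $Q$ is its cokernel, then $\xi$ factors as $A\to\Sigma^{m-1}Q\to\Sigma^mB$. We conclude by induction on $m$.

(b) $\Rightarrow$ (c). Applying the shifts of (b) repeatedly, we get for every $m\ge0$
\[
\D^{\ge-m}=\V\star\Hc\star\Sigma\Hc\star\cdots\star\Sigma^m\Hc\subseteq\V\star\U .
\]
Since $\ts$ is bounded, every object lies in some $\D^{\ge-m}$.

(c) $\Rightarrow$ (b). Let $K\in\D^{\ge0}$ and take a triangle $V\to K\to U\to\Sigma V$ with $V\in\V$ and $U\in\U$. Both $K$ and $\Sigma V$ lie in $\D^{\ge0}$, so $U\in\Hc$.

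Finally, condition (c) is self-dual and invariant under shifts, and (d) is a shift of the dual of (b). Hence (c) and (d) are equivalent.
\end{proof}

The next result is the core of the paper.

\begin{thm}\label{thm:square}
Let $\ts_i=(\U_i,\V_i)$, for $i=0,1,2,3$, be bounded $t$-structures on $\D$ with $\ts_0\le\ts_1\le\ts_3$ and $\ts_0\le\ts_2\le\ts_3$. Assume that $\ts_1$ and $\ts_2$ are faithful.
\begin{enumerate}
\item If $\Hc_{[\ts_0,\ts_1]}\subseteq\Hc_{[\ts_2,\ts_3]}$, then $\ts_0$ is faithful.
\item If $\Hc_{[\ts_2,\ts_3]}\subseteq\Hc_{[\ts_0,\ts_1]}$, then $\ts_3$ is faithful.
\end{enumerate}
\end{thm}

\begin{proof}
(a) In this proof $\Hc$, $\D^{\ge0}$, $H^0$ and the truncations refer to $\ts_0$. Let $K\in\D^{\ge0}$. By Proposition \ref{prop:cogen} it is enough to find a morphism from $K$ to an object of $\Hc$ that is a monomorphism on $H^0$.

Proposition \ref{prop:cogen}(c), applied first to $\ts_2$ and then to $\ts_1$, gives triangles
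\[
V_2\to K\xrightarrow{\ a\ }U_2\to\Sigma V_2,\qquad
V_1\to U_2\xrightarrow{\ b\ }U_1\to\Sigma V_1
\]
with $V_i\in\V_i$ and $U_i\in\U_i$. Both $V_1$ and $V_2$ lie in $\V_0=\D^{\ge1}$. Therefore $H^0(a)$ and $H^0(b)$ are monomorphisms, and $U_2,U_1\in\D^{\ge0}$. In particular $N:=\tau^{\le0}U_1$ belongs to $\Hc$.

Consider the truncation triangle $N\xrightarrow{\iota}U_1\to\tau^{\ge1}U_1\to\Sigma N$. By Lemma \ref{lem:interval} and the hypothesis,
\[
\tau^{\ge1}U_1\in\Hc_{[\ts_0,\ts_1]}\subseteq\Hc_{[\ts_2,\ts_3]}\subseteq\V_2 .
\]
Thus $\Hom(U_2,\tau^{\ge1}U_1)=0$, and $b=\iota b'$ for some $b'\colon U_2\to N$. Since $H^0(\iota b'a)=H^0(b)H^0(a)$ is a monomorphism, so is $H^0(b'a)$. Hence $b'a\colon K\to N$ is the required morphism.

(b) Apply (a) in $\D^{\mathrm{op}}$, with $(\ts_3,\ts_2,\ts_1,\ts_0)$ in the role of $(\ts_0,\ts_1,\ts_2,\ts_3)$, and use Remark \ref{rem:op}.
\end{proof}

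\begin{rem}
Under the hypothesis of (a), an object of $\U_1\cap\U_2$ has no nonzero morphism to its own truncation $\tau_0^{\ge1}$, so $\U_0=\U_1\cap\U_2$. Intersections of this kind are those of Bondal's \emph{consistent pairs} of $t$-structures. Bondal used them to construct the perverse coherent $t$-structures from the standard one and its dual \cite{Bo}, and the induction in Theorem \ref{thm:family} below follows that pattern. What is added here is that these operations preserve faithfulness.
\end{rem}

\begin{example}
It is not enough for a $t$-structure to lie between two faithful ones. Let $\D$ be the bounded derived category of representations of the quiver $1\to2$, with standard $t$-structure $\ts$ and simple objects $S_1,S_2$, where $S_2$ is projective. Tilting at the torsion pair $(\operatorname{add}S_2,\operatorname{add}S_1)$ gives an element of $[\Sigma\ts,\ts]$ whose heart $\operatorname{add}(S_2\oplus\Sigma S_1)$ is semisimple. It is not faithful, because $\Hom(\Sigma S_1,\Sigma^2S_2)\ne0$.
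\end{example}

\subsection{Families indexed by perversities}

\begin{defn}\label{def:family}
A \textbf{perverse family} of type $(n,c)$ on $\D$ consists of bounded $t$-structures $\ts_p$, for $p\in\Pv(n,c)$, with the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item $\ts_{p+1}=\Sigma^{-1}\ts_p$, and $\ts_p\le\ts_q$ whenever $p\le q$.
\item If $p\le q$ and $p(e)=q(e)$ for all $e>d$, then $\Hc_{[\ts_p,\ts_q]}$ depends only on the restrictions of $p$ and $q$ to $\{0,\dots,d\}$.
\end{enumerate}
We call $p$ faithful if $\ts_p$ is faithful.
\end{defn}

\begin{lem}\label{lem:cross}
In a perverse family, let $p_1$ and $p_2$ be faithful. Suppose that, for some $d$, we have $p_1(e)\ge p_2(e)$ for $e\le d$ and $p_1(e)\le p_2(e)$ for $e>d$. Then $\min(p_1,p_2)$ and $\max(p_1,p_2)$ are faithful.
\end{lem}

\begin{proof}
Put $p_0=\min(p_1,p_2)$ and $p_3=\max(p_1,p_2)$. For $e>d$ we have $p_0(e)=p_1(e)$ and $p_2(e)=p_3(e)$. For $e\le d$ we have $p_0(e)=p_2(e)$ and $p_1(e)=p_3(e)$. By (P2),
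\[
\Hc_{[\ts_{p_0},\ts_{p_1}]}=\Hc_{[\ts_{p_2},\ts_{p_3}]},
\]
so both parts of Theorem \ref{thm:square} apply.
\end{proof}

\begin{thm}\label{thm:family}
If the two extreme elements of $\Pv(n,c)$ are faithful in a perverse family of type $(n,c)$, then every $p\in\Pv(n,c)$ is faithful.
\end{thm}

\begin{proof}
By (P1), all constant functions and all functions $e\mapsto a-ce$ are faithful. Fix $p$, and for $0\le d\le n$ put $q_d(e):=p(\min(e,d))$. Then $q_d\in\Pv(n,c)$, the function $q_0$ is constant, and $q_n=p$. We show that if $q_d$ is faithful and $d<n$, then $q_{d+1}$ is faithful.

Let $s(e):=p(d+1)+c(d+1-e)$. For $e\le d$ we have $s(e)\ge p(e)=q_d(e)$. For $e>d$ we have $s(e)\le p(d+1)\le p(d)=q_d(e)$. By Lemma \ref{lem:cross}, the function $r:=\min(s,q_d)$ is faithful. It agrees with $p$ for $e\le d$ and with $s$ for $e>d$.

Now compare $r$ with the constant function $p(d+1)$. We have $r(e)\ge p(d+1)$ for $e\le d$ and $r(e)\le p(d+1)$ for $e>d$. By Lemma \ref{lem:cross} again, $\max(r,p(d+1))=q_{d+1}$ is faithful.
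\end{proof}

\section{The two extreme perversities}

We work in Setting \ref{setting}. Call a sheaf \textbf{flat} if its stalks are torsion-free, and let $\F(X)$ be the class of flat sheaves on $X$. When $\Lambda$ is a field, every sheaf is flat. The class of flat sheaves is closed under extensions, inverse images, extension by zero along separated \'etale morphisms, and tensor products with flat lisse sheaves.

\begin{lem}\label{lem:lisse}
Every lisse sheaf on a smooth connected variety is a quotient of a flat lisse sheaf.
\end{lem}

\begin{proof}
We may assume that $\Lambda$ is not a field, so that its proper quotients are finite. View the sheaf as a representation $M$ of the fundamental group $\Pi$. Let $T\subseteq M$ be the torsion submodule, and let $0\ne a\in\Lambda$ annihilate $T$. The kernel $\Pi'$ of the action on $M/aM$ has finite index, and it is open in the \'etale case.

Choose a $\Lambda$-linear retraction $M\to T$. It factors through $M/aM$, and $T$ embeds in $M/aM$, so the retraction is $\Pi'$-equivariant. Hence, as a representation of $\Pi'$, the module $M$ is the direct sum of a torsion-free representation and of $T$ with the trivial action. It is therefore a quotient of a torsion-free representation $L'$ of $\Pi'$ of finite rank. The induced representation of $L'$ maps onto $M$.
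\end{proof}

The only condition that we need on the base field is the following one.
\begin{enumerate}
\item[(Z)] The standard $t$-structure of $D^b_c(X)$ is faithful for every variety $X$ of dimension zero.
\end{enumerate}

\begin{lem}\label{lem:Z}
Condition \textup{(Z)} holds if $k$ is algebraically closed or finite, and also if $\Lambda$ is finite.
\end{lem}

\begin{proof}
We may take $X=\operatorname{Spec}k'$ with $k'/k$ finite. By Proposition \ref{prop:cogen}(d) we must find, for $K\in D^{\le0}$, a sheaf $L$ and a morphism $L\to K$ that is onto $\mathsf H^0K$.

Suppose that $k$ is algebraically closed or finite. Choose an epimorphism $L\to\mathsf H^0K$ with $L$ flat. The obstruction to lifting it to $K$ lies in $\Hom(L,\Sigma\tau^{\le-1}K)$. This group is zero, since $H^q(X,L^\vee\otimes\mathsf H^iK)=0$ for $q\ge2$ and all $i$.

If $\Lambda$ is finite, represent $K$ by a complex of discrete Galois modules. Its module of $0$-cycles is the union of its finite submodules, and one of these maps onto $\mathsf H^0K$.
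\end{proof}

\begin{defn}
Let $K\in D^b_c(X)$. A subsheaf $M\subseteq\mathsf H^0K$ is \textbf{covered} if there is a morphism $F\to K$ with $F\in\F(X)$ such that the image of $F\to\mathsf H^0K$ contains $M$. The variety $X$ \textbf{has flat covers} if $\mathsf H^0K$ is covered for every $K\in D^b_c(X)$.
\end{defn}

Since $\Hom(F,\tau^{\le0}K)=\Hom(F,K)$, one may always assume that $K\in D^{\le0}$. For such $K$, the sheaf $\mathsf H^0K$ is covered if and only if $K\in\F(X)\star D^{\le-1}$.

\begin{lem}\label{lem:transfer}
Let $K\in D^b_c(X)$ lie in $D^{\le0}$.
\begin{enumerate}
\item Let $K_1$ be the cone of a morphism $F\to K$ with $F\in\F(X)$. If $\mathsf H^0K_1$ is covered, then so is $\mathsf H^0K$.
\item Let $g\colon X'\to X$ be an \'etale morphism of varieties whose image contains every point at which $\mathsf H^0K$ has a nonzero stalk. If $\mathsf H^0(g^*K)$ is covered, then so is $\mathsf H^0K$.
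\item Let $f\colon X\to B$ be a morphism to a variety that has flat covers, and assume that $R^qf_*\mathsf H^iK=0$ for all $i$ and all $q\ge2$. Then the image of the counit $f^*R^0f_*\mathsf H^0K\to\mathsf H^0K$ is covered.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $K_1\in D^{\le0}$, so $K\in\F(X)\star\F(X)\star D^{\le-1}=\F(X)\star D^{\le-1}$.

(b) If $F\to g^*K$ is onto $\mathsf H^0(g^*K)$, then the adjoint morphism $g_!F\to K$ is onto $\mathsf H^0K$, as one sees on stalks.

(c) The hypothesis gives $Rf_*\tau^{\le-1}K\in D^{\le0}$. Hence the morphism $K\to\mathsf H^0K$ induces an epimorphism $\mathsf H^0(Rf_*K)\to R^0f_*\mathsf H^0K$. Choose $F\in\F(B)$ and a morphism $F\to Rf_*K$ that is onto $\mathsf H^0(Rf_*K)$. By naturality of the counit, the adjoint morphism $f^*F\to K$ induces the composite
\[
f^*F\twoheadrightarrow f^*R^0f_*\mathsf H^0K\longrightarrow\mathsf H^0K .\qedhere
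\]
\end{proof}

For algebraically closed $k$ and field coefficients, the next theorem is equivalent to the results of Nori \cite{No} and Barrett \cite{Ba}. The idea of an induction along fibrations in affine lines is Nori's.

\begin{thm}\label{thm:flat}
If \textup{(Z)} holds, then every variety has flat covers.
\end{thm}

\begin{proof}
We use induction on the dimension $d$. For $d=0$ the claim follows from (Z), Proposition \ref{prop:cogen}(d) and Lemma \ref{lem:lisse}. Let $d\ge1$, and assume the claim for all varieties of smaller dimension.

\medskip
\textbf{Step 1}: reduction to $\PP^d$. Suppose that $\PP^d$ has flat covers. Then so does $\Af^d$: extend a complex by zero, cover it, and restrict. An affine variety $X$ of dimension at most $d$ admits a finite morphism $f\colon X\to\Af^d$. For such $f$ the higher direct images vanish and the counit $f^*f_*G\to G$ is onto for every sheaf $G$. So $X$ has flat covers by Lemma \ref{lem:transfer}(c). The general case follows from Lemma \ref{lem:transfer}(b), applied to a finite affine open cover.

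From now on, $K\in D^{\le0}$ is a complex on $\PP^d$.

\medskip
\textbf{Step 2}: there is a dense open $U\subseteq\PP^d$ such that $\mathsf H^0(K|_U)$ is covered. Start with a dense affine open $U\subseteq\Af^d$ on which $\mathsf H^0K$ is lisse. By Lemma \ref{lem:lisse} there is an epimorphism $\varphi\colon L\to\mathsf H^0(K|_U)$ with $L$ flat and lisse. Put $K':=L^\vee\otimes K|_U$. Then $K'\in D^{\le0}$, and $\varphi$ is a global section of $\mathsf H^0K'=L^\vee\otimes\mathsf H^0(K|_U)$.

Let $f\colon U\to\Af^{d-1}$ be a coordinate projection. By (F1), the finitely many nonzero sheaves $R^qf_*\mathsf H^iK'$ with $q\ge2$ are supported in dimension at most $d-2$. Choose a dense open $B\subseteq\Af^{d-1}$ on which they vanish, and replace $U$ by $f^{-1}(B)$.

The germs of the global section $\varphi$ lie in the image of the counit $f^*R^0f_*\mathsf H^0K'\to\mathsf H^0K'$. By Lemma \ref{lem:transfer}(c) and induction, there is a morphism $F\to K'$ with $F\in\F(U)$ whose image contains all these germs. The composite
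\[
F\otimes L\to L^\vee\otimes K|_U\otimes L\to K|_U
\]
then has image containing that of $\varphi$, as one checks on stalks. This proves the claim.

\medskip
\textbf{Step 3}: conclusion. Let $j\colon U\to\PP^d$ be the inclusion. Step 2 and adjunction give a morphism $j_!F'\to K$, with $F'$ flat, whose cone has vanishing $\mathsf H^0$ on $U$. By Lemma \ref{lem:transfer}(a) we may replace $K$ by this cone. Thus we may assume that $\mathsf H^0K$ is supported on a closed subset $Z\subsetneq\PP^d$.

Choose a closed point $o\notin Z$ near which all the sheaves $\mathsf H^iK$ are lisse. By Lemma \ref{lem:transfer}(b) we may pass to a finite extension of $k$ and assume that $o$ is rational. Let
\[
\pi\colon P:=\PP^d\setminus\{o\}\longrightarrow\PP^{d-1}
\]
be the projection from $o$. Its fibres are affine lines.

We claim that $R^q\pi_*(G|_P)=0$ for $q\ge2$ and every sheaf $G$ on $\PP^d$ that is lisse near $o$. The blow-up $\widetilde P$ of $\PP^d$ at $o$ is a $\PP^1$-bundle over $\PP^{d-1}$. The exceptional divisor $E$ is a section, and $P=\widetilde P\setminus E$. The inverse image of $G$ on $\widetilde P$ is lisse near $E$. By (F2) and proper base change, the stalk of $R^q\pi_*(G|_P)$ at $y$ is $H^q(\pi^{-1}(y),G)$. This vanishes for $q\ge2$ by (F1), which proves the claim.

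The claim applies to every $G=\mathsf H^iK$. Moreover, $\pi|_Z$ is proper and affine, hence finite. So the counit $\pi^*R^0\pi_*\mathsf H^0(K|_P)\to\mathsf H^0(K|_P)$ is onto. By Lemma \ref{lem:transfer}(c) and induction, $\mathsf H^0(K|_P)$ is covered. Since $Z\subseteq P$, Lemma \ref{lem:transfer}(b) shows that $\mathsf H^0K$ is covered.
\end{proof}

\begin{cor}\label{cor:extreme}
Assume \textup{(Z)}. For every variety $X$, the $t$-structures on $D^b_c(X)$ of the perversities $e\mapsto0$ and $e\mapsto-2e$ are faithful.
\end{cor}

\begin{proof}
Let $\mathcal W$ be the closure under extensions of the classes $\Sigma^{-m}\F(X)$ with $m\ge1$. Theorem \ref{thm:flat} gives $D^{\le m}=\Sigma^{-m}\F(X)\star D^{\le m-1}$ for every $m$. By iteration,
\begin{equation}\label{eq:rev}
D^b_c(X)=\mathcal W\star D^{\le0}.
\end{equation}
As $\mathcal W\subseteq D^{\ge1}$, the zero perversity is faithful by Proposition \ref{prop:cogen}.

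Now let $p(e)=-2e$. Verdier duality turns \eqref{eq:rev} into $D^b_c(X)=\DD(D^{\le0})\star\DD(\mathcal W)$. By a shift of Proposition \ref{prop:cogen}(c), it is enough to prove that
\[
\DD(D^{\le0})\subseteq{}^pD^{\ge0}\qquad\text{and}\qquad\DD(\F(X))\subseteq{}^pD^{\le0}.
\]
Let $S$ be a stratum of dimension $e$ in a sufficiently fine stratification. On complexes over $S$ with lisse cohomology, $\DD$ acts on stalks as $\Sigma^{2e}R\Hom_\Lambda(-,\Lambda)$.

If $K\in D^{\le0}$, then $i_S^!\DD K=\DD\, i_S^*K$ lies in $D^{\ge-2e}$. This is the first inclusion.

If $F$ is flat, then $i_S^!F\in D^{\ge0}$, and $\mathsf H^0(i_S^!F)$ is flat, being a subsheaf of $i_S^*F$. As $\Lambda$ has global dimension at most one, the $\Lambda$-dual of each stalk of $i_S^!F$ has cohomology only in degrees $\le0$. Hence $i_S^*\DD F=\DD\,i_S^!F$ lies in $D^{\le-2e}$. This is the second inclusion.
\end{proof}

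\section{Derived categories of perverse hearts}

\subsection{Constructible sheaves}

\begin{lem}\label{lem:isfamily}
If $\dim X\le n$, then the $t$-structures $\ts_p$, for $p\in\Pv(n,2)$, form a perverse family on $D^b_c(X)$.
\end{lem}

\begin{proof}
Property (P1) is immediate from the definition. For (P2), let $p\le q$ agree in dimensions greater than $d$, and let
\[
0\ne K\in\Hc_{[\ts_p,\ts_q]}={}^pD^{\ge1}\cap{}^qD^{\le0}.
\]
Let $Z$ be the closure of the support of $K$, and put $e=\dim Z$. Choose a stratification adapted to $K$ in which $Z$ is a union of strata, and a stratum $S$ of dimension $e$ that is open in $Z$. Then $i_S^!K\cong i_S^*K$ is nonzero and lies in $D^{\ge p(e)+1}\cap D^{\le q(e)}$. Therefore $p(e)<q(e)$, and so $e\le d$.

Thus every object of $\Hc_{[\ts_p,\ts_q]}$ is supported in dimension at most $d$. For complexes with such support, the conditions defining ${}^pD^{\ge1}$ and ${}^qD^{\le0}$ involve only strata of dimension at most $d$.
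\end{proof}

\begin{thm}\label{thm:main}
In Setting \ref{setting}, assume that $k$ is algebraically closed or finite, or that $\Lambda$ is finite, or more generally that \textup{(Z)} holds. Then, for every variety $X$ and every perversity $p$, the realization functor
\[
D^b({}^p\!\Perv(X,\Lambda))\longrightarrow D^b_c(X,\Lambda)
\]
is an equivalence.
\end{thm}

\begin{proof}
Condition (Z) holds in the listed cases by Lemma \ref{lem:Z}. The $t$-structures $\ts_p$ form a perverse family by Lemma \ref{lem:isfamily}, and its extreme members are faithful by Corollary \ref{cor:extreme}. By Theorem \ref{thm:family} every $\ts_p$ is faithful, and Theorem \ref{thm:real} applies.
\end{proof}

Condition (Z) is the case $\dim X=0$ of the conclusion. So, for any $k$ and $\Lambda$ as in Setting \ref{setting}, the equivalence holds for all perversities as soon as it holds for the middle one.

\begin{cor}
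Under the hypotheses of Theorem \ref{thm:main}, the following statements hold.
\begin{enumerate}
\item For $A,B\in{}^p\!\Perv(X,\Lambda)$ and $m\ge0$, the Yoneda group $\Ext^m(A,B)$ of this abelian category is $\Hom_{D^b_c(X,\Lambda)}(A,\Sigma^mB)$.
\item For fixed $X$ and $\Lambda$, the categories ${}^p\!\Perv(X,\Lambda)$ are all derived equivalent.
\item The Verdier dual of each $\ts_p$ is faithful. For integral coefficients these are the $t$-structures denoted by $p^+$ in \textup{\cite[\S3.3]{BBD}}.
\end{enumerate}
\end{cor}

\begin{proof}
Items (a) and (b) are immediate from the theorem. Item (c) follows from Remark \ref{rem:op} and Proposition \ref{prop:cogen}(c).
\end{proof}

\subsection{Coherent sheaves}

Let $G$ be a linear algebraic group over an algebraically closed field, acting on a variety $X$ of dimension at most $n$. Put $\D=D^b(\Coh^GX)$. Let $x$ range over the generic points of the $G$-stable closed subsets of $X$, and write $\dim x$ for the dimension of the closure of $x$. For $p\in\Pv(n,1)$ define
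\begin{align*}
K\in{}^p\D^{\le0}&\iff H^i(K_x)=0\ \text{ for all $x$ and all }i>p(\dim x),\\
K\in{}^p\D^{\ge0}&\iff H^i_{\mathfrak m_x}(K_x)=0\ \text{ for all $x$ and all }i<p(\dim x).
\end{align*}
By the theorem of Deligne, Bezrukavnikov and Arinkin \cite[\S3]{AB}, this is a bounded $t$-structure. Its heart ${}^p\!\Coh^G(X)$ is the category of \textbf{perverse coherent sheaves}. Grothendieck duality exchanges, up to shift, the $t$-structures of $p$ and of $e\mapsto-e-p(e)$.

The next result was known for affine schemes without a group action \cite{PV}, and for the middle perversity on the nilpotent cone \cite{Bz,Ac2}.

\begin{thm}\label{thm:coherent}
For every $p\in\Pv(n,1)$, the realization functor $D^b({}^p\!\Coh^G(X))\to D^b(\Coh^GX)$ is an equivalence.
\end{thm}

\begin{proof}
These $t$-structures satisfy (P1). If $x$ is a generic point of the support of $K$, then $K_x$ has cohomology of finite length, so $H^i_{\mathfrak m_x}(K_x)=H^i(K_x)$ for all $i$. Property (P2) now follows as in Lemma \ref{lem:isfamily}, and we have a perverse family of type $(n,1)$.

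The zero perversity gives the standard $t$-structure. It satisfies Proposition \ref{prop:cogen}(c) by the brutal truncation of complexes. The perversity $e\mapsto-e$ gives a shift of its Grothendieck dual, which is faithful by Remark \ref{rem:op}. We conclude by Theorems \ref{thm:family} and \ref{thm:real}.
\end{proof}

We end with two illustrations of Theorem \ref{thm:main}. A perversity is written as the list of its values.

\begin{example}
On a curve, the middle perversity is $(0,-1)=\min\big((1,-1),(0,0)\big)$. The two perversities on the right are shifts of the extreme ones, so a single square gives Beilinson's theorem for curves. In dimension $n$, the proof of Theorem \ref{thm:family} reaches any perversity with at most $2n$ squares. In particular $D^b_c(X,\ZZ)$ is the bounded derived category of the integral perverse sheaves of middle perversity, for every complex variety $X$.
\end{example}

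\begin{example}\label{ex:threefold}
Let $X=\Af^3_{\mathbb C}$, $\Lambda=\QQ$ and $p=(0,-2,-4,-4)$. Let $j\colon\mathbb G_m^3\to X$ be the inclusion of the torus, and let $A=\Sigma^4\QQ$, which is $p$-perverse on $\mathbb G_m^3$.

Along the coordinate planes, $Rj_*A$ has cohomology in degree $-3>p(2)$. The costalk of $j_!A$ at the origin is $\Sigma^4R\Gamma_c(\mathbb G_m^3,\QQ)$, which has cohomology in degree $-1<p(0)$. So neither $Rj_*$ nor $j_!$ is $t$-exact, although $j$ is affine.

Nevertheless $p=\max\big((0,-2,-4,-6),(-4,-4,-4,-4)\big)$, and one application of Lemma \ref{lem:cross} shows that $p$ is faithful.
\end{example}

\end{document}
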